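\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathbb V}
\newcommand{\KK}{\mathbb K}
\newcommand{\cM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\oJ}{\overline{\mathcal J}}
\newcommand{\TC}{\widetilde{\mathcal C}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ud}{\underline d}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\slk}{\operatorname{sl}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
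\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\title[Smooth compactifications and quantum Lefschetz in every genus]{A smooth compactification of the space of curves in projective space and quantum Lefschetz in every genus\\ {\tiny via logarithmic geometry and compactified Jacobians}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every genus $g$ we construct a smooth modular compactification of the space of maps of degree $d>2g-2$ to projective space, on which the direct images of all positive powers of the universal line bundle are locally free. It receives a virtually birational morphism from a logarithmic modification of Kontsevich's space. The resulting reduced invariants of complete intersections have a closed expression in terms of the $I$-function, and they differ from Gromov--Witten invariants by an explicit sum over two-level graphs. The comparison is an identity of cycles, and it extends to nef hypersurfaces of any smooth projective variety.
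\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In genus zero, the Gromov--Witten invariants of a complete intersection $X\subseteq\PP^r$ are integrals of an Euler class over a smooth compactification of the space of curves in $\PP^r$ \cite{Kon,KKP}. In positive genus the space of stable maps is singular, and the vector bundle no longer exists. In genus one this was remedied in three steps. R. Vakil and A. Zinger built a smooth compactification carrying the required bundles \cite{VZ}; J. Li and Zinger compared their Euler classes with Gromov--Witten invariants \cite{LZ}; and Zinger computed them \cite{Zin}. The first step was extended to genus two by Y. Hu, Li, and J. Niu \cite{HLN}, and in modular form by L. Battistella and F. Carocci \cite{BC}.

We give a version of all three steps in every genus. To do so we reverse an arrow: our smooth model is the target, rather than the source, of a birational morphism.

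\begin{main}\label{A}
Let $2g-2+n>0$, $r\geq1$, and $d>\max(2g-2,g)$. There is a smooth, proper, irreducible Deligne--Mumford stack $\cP_{g,n}(\PP^r,d)$, containing $\cM_{g,n}(\PP^r,d)$ as a dense open substack, which parametrises:
\begin{itemize}
\item a quasistable $n$-pointed curve $C$ of genus $g$;
\item a semistable line bundle $L$ of degree $d$ on $C$;
\item $r+1$ sections of $L$, not all identically zero on any subcurve where the semistability inequality is an equality.
\end{itemize}
The complex $R\pi_*L^{\ell}$ is a vector bundle for every $\ell\geq1$. Moreover, there are a logarithmic modification $\tM_{g,n}(\PP^r,d)$ of $\oM_{g,n}(\PP^r,d)$ and a morphism
\[\varphi\colon\tM_{g,n}(\PP^r,d)\to\cP_{g,n}(\PP^r,d)\]
which sends the virtual class to the fundamental class.
\end{main}

The morphism $\varphi$ twists $f^*\OO(1)$ by a piecewise-linear function $\lambda$. The twist makes sense for any target, and our main result computes its effect on virtual classes.

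\begin{main}\label{B}
Let $Y$ be a smooth projective variety and $L$ a nef line bundle on it. Let $X\subseteq Y$ be the zero locus of a transverse section of $E=\bigoplus_aL^{\ell_a}$, with all $\ell_a\geq1$. Assume that $2g-2+n>0$ and $L\cdot\beta>\max(2g-2,0)$. On a logarithmic modification $\tM_{g,n}(Y,\beta)$ of the whole space of stable maps, $\mathcal E=\bigoplus_aR\pi_*\big(f^*L(\lambda)\big)^{\ell_a}$ is a vector bundle, and
\begin{equation}\label{eq:main}
e(\mathcal E)\cap[\tM_{g,n}(Y,\beta)]^\vir=[\tM_{g,n}(X,\beta)]^\vir+\sum_\Gamma\gamma_\Gamma\cap[\cM_\Gamma]^\vir.
\end{equation}
The first term on the right pushes forward to $[\oM_{g,n}(X,\beta)]^\vir$. The sum runs over finitely many two-level graphs. The stack $\cM_\Gamma$ parametrises maps whose lower level lies in $X$ and has $L$-degree less than $L\cdot\beta$. The class $\gamma_\Gamma$ is given by the explicit formula \eqref{eq:gamma}.
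\end{main}

For a nef hypersurface one may take $L=\OO_Y(X)$; for the quintic threefold the condition in positive genus is then $5d>2g-2$. Theorem \ref{B} gives one answer to Zinger's question about a higher genus analogue of the hyperplane theorem \cite[Question 3]{ZinQ}.

For a smooth complete intersection $X\subseteq\PP^r$ of multidegree $(\ell_a)$, we call the localised Euler class of $\bigoplus_a\pi_*L^{\ell_a}$ on $\cP_{g,n}(\PP^r,d)$ the \emph{reduced class} of $X$.

\begin{main}\label{C}
In the range of Theorem \ref{A}, the reduced class is the image under $\varphi$ of the right-hand side of \eqref{eq:main}. For $n\geq1$ and suitable stability conditions, the generating series of the reduced classes of genus $g$ is a residue of the $I$-function of $X$ against a fixed class on a single compactified Jacobian; see \eqref{eq:I}. If $X$ is Calabi--Yau, this series is a rational function whose only possible pole is the conifold point, of order at most $3g-2+n$.
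\end{main}

Two limitations should be stated at once. First, $\cP_{g,n}(\PP^r,d)$ is not a desingularisation of the main component of $\oM_{g,n}(\PP^r,d)$, and our reduced invariants are not those of \cite{VZ,BC}. Second, the recursion given by \eqref{eq:main} does not determine the classes with $L\cdot\beta\leq2g-2$.

\subsection{Special subcurves}
The obstruction to smoothness, and to the hyperplane property, is the group $H^1(C,f^*\OO(1))$. The method of \cite{RSW,BC} removes it by factoring $f$ through a more singular curve on which the line bundle is not special.

This is impossible in genus three. Take a smooth plane quartic $B$ and a transverse line, glued at one of their four common points. The resulting map has genus three and degree five. It is smoothable, because the nodes of a plane curve can be smoothed independently. Every curve through which it factors contains a copy of $B$, and $\OO_B(1)=\omega_B$ is special.

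\subsection{Twisting instead of contracting}
We keep the curve nodal and change the line bundle. If the total degree exceeds $2g-2$, a vertical twist can move degree onto the special subcurves until none is left. We choose the smallest effective twist which makes the line bundle semistable.

The equations of $X$ give a section of the twisted bundle, but this section only tests the part of the curve where $\lambda=0$. Its zero locus is therefore larger than the space of maps to $X$. To compute the difference we switch $\lambda$ on one level at a time. Each step modifies the obstruction complex along a smooth divisor, and its effect is given by a residual intersection formula.

\subsection{Relation to other work and further directions}

\subsubsection{Reduced invariants}
Reduced invariants in all genera were defined by blowing up sheaves in \cite{HL,CMMP}. The spaces obtained there need not be smooth, they have no modular description, and the comparison with Gromov--Witten invariants is left as a conjecture. For quasimaps of genus two a comparison is proved in \cite{LLO}. A symplectic definition is given in \cite{Xu}. We make no claim about any of these invariants.

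\subsubsection{Computations in Gromov--Witten theory}
H. Fan and Y.-P. Lee proved by localisation that the invariants of an ample hypersurface, with ambient insertions, are determined by those of $Y$ and by those with $X\cdot\beta\leq2g-2$ \cite{FL}. Related recursions come from mixed spin $P$-fields \cite{CLLL} and from the logarithmic gauged linear sigma model \cite{GJR,CJR}. Degeneration gives an algorithm for all complete intersections \cite{ABPZ}. Thus the existence of a recursion in our range is known. What is new is the vector bundle, the exact formula for its Euler class, and the realisation of this class on a smooth moduli space, where it can be summed over all degrees.

Correcting an Euler class by one boundary divisor at a time is an idea of A. Gathmann in genus zero \cite{Gat}. For $(g,n)=(0,3)$ our space is the projective space of tuples of binary forms, and $\varphi$ is the counterpart of A. Givental's map to it \cite{Giv}. The rational function in Theorem \ref{C} has the shape of the holomorphic ambiguity of the B-model; it would be interesting to know the precise relation.

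\subsubsection{Compactified Jacobians and level graphs}
Semistable line bundles on nodal curves come from \cite{OS,Cap,KP,Mel}, and using a section to break ties comes from the theory of stable pairs \cite{Tha}. Given these, the smoothness in Theorem \ref{A} is elementary. Subdividing the moduli space so that a line bundle acquires a stable twist is due to \cite{AP,HMPPS}, with smooth refinements in \cite{Mol}; there it serves to study the Abel--Jacobi section. Alignments and level graphs are taken from \cite{RSW,MW,BCGGM,BC}.

\subsection{Plan of the paper}
In \S\ref{s:pre} we discuss semistability and prove the residual intersection formula. In \S\ref{s:twist} we construct the twist and the modification on which it lives. Theorem \ref{B} is proved in \S\ref{s:QL}. Theorems \ref{A} and \ref{C} are proved in \S\ref{s:P}, which ends with a numerical check on the quintic.

\subsection{Notations and conventions}
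We work over $\mathbb C$, with rational Chow groups \cite{Kre}. Throughout, $2g-2+n>0$ and $d>\max(2g-2,0)$. A logarithmic modification may include a root construction. Universal curves are denoted by $\pi$, and pushforwards along closed immersions are omitted. We write $\oM_{g,n}(X,\beta)$ for the union over all classes of $X$ mapping to $\beta$.

Subcurves are identified with non-empty sets $A$ of vertices of the dual graph, and $k_A$ is the number of edges from $A$ to its complement. A function on vertices is extended to such sets by summation. For a vector bundle $V$ of rank $q$ we put $e_z(V)=\sum_ic_i(V)z^{q-i}$.

\section{Preliminaries and background material}\label{s:pre}

\subsection{Piecewise-linear functions and subdivisions}\label{ss:log}
We use two standard constructions; see \cite{CCUW,RSW,MW,Mol}.

First, consider a function $\lambda$ on the tropicalisation of a logarithmic curve, linear with integral slopes on the edges and constant on the legs. It defines a line bundle $\OO(\lambda)$. The degree of $\OO(\lambda)$ on the component $C_v$ is the sum $\dv\lambda(v)$ of the outgoing slopes at $v$. If $\lambda\geq0$, there is a canonical section $1_\lambda$. It vanishes identically on $C_v$ if $\lambda(v)>0$. Otherwise it vanishes on $C_v$ only at nodes, to the order given by the slope.

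Second, consider a subdivision of the tropical moduli space of curves into simplicial cones, with compatible finite index sublattices for which the cones are unimodular. It defines a smooth stack with normal crossings boundary, which is proper, birational, and of Deligne--Mumford type over the moduli stack of curves. Boundary divisors correspond to rays. A compatible subdivision of the universal tropical curve, with integral edge lengths, defines a destabilisation of the universal curve.

\subsection{Semistable line bundles}
A \emph{polarisation} $\theta$ of degree $d$ assigns real numbers with sum $d$ to the vertices of each stable graph of type $(g,n)$, invariantly under isomorphisms and additively under edge contractions. We extend it to prestable curves by zero on the components contracted by stabilisation. It is \emph{generic} if $\theta(A)\notin\frac12\mathbb Z$ for every proper subcurve $A$ of a stable curve.

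\begin{dfn}
Let $\ud$ be a multidegree of total degree $d$ on a prestable curve. The \emph{slack} of a subcurve is
\[\slk(A)=\ud(A)-\theta(A)+\tfrac12k_A.\]
We call $\ud$ \emph{semistable} if all slacks are non-negative, and $A$ \emph{tight} if $\slk(A)=0$.
\end{dfn}

The whole curve is always tight. Passing to complements shows that a semistable multidegree satisfies
\begin{equation}\label{eq:twosided}
|\ud(A)-\theta(A)|\leq\tfrac12k_A,\qquad\text{that is,}\qquad0\leq\slk(A)\leq k_A.
\end{equation}

\begin{rem}\label{rem:subdiv}
Subdivide some edges, and set $\ud=0$ on the new vertices. Let $A$ be a set of vertices of the new graph, and $A_0$ its subset of old vertices. If $A_0$ is empty, then $\slk(A)>0$. Otherwise $\slk(A)\geq\slk(A_0)$, the latter being computed on the old graph. Equality holds if $A$ consists of $A_0$ and the new vertices on edges with both ends in $A_0$. Hence semistability is unaffected by subdivision, and if $A$ is tight then so is $A_0$.
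\end{rem}

\begin{lem}\label{lem:max}
Let $\ud$ and $\ud'=\ud+\dv\nu$ be semistable, where $\nu$ is linear with integral slopes on the edges. The set $A$ of vertices where $\nu$ is maximal is tight for $\ud'$.
\end{lem}
\begin{proof}
We have $\dv\nu(A)\leq-k_A$. By \eqref{eq:twosided}, the slack of $A$ for $\ud'$ is at most zero.
\end{proof}

A curve is \emph{quasistable} if it is obtained from a stable curve by replacing some nodes with a single $\PP^1$, called exceptional. By a \emph{semistable line bundle} on a quasistable curve we mean one of semistable multidegree, with degree one on each exceptional component. These pairs form an open substack $\mathfrak J$, of finite type, of the smooth and irreducible universal Picard stack of degree $d$. If $n\geq1$ and $\theta$ is generic, adding a trivialisation at the marking $x_1$ gives a smooth proper Deligne--Mumford stack $\oJ$ \cite{KP,Mel}; see \cite{HMPPS} for this formulation.

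\subsection{$h^1$-vanishing}
\begin{dfn}
A polarisation is \emph{positive} if every semistable line bundle on a quasistable curve has degree at least $\max(0,2p_a(A)-1)$ on every connected subcurve $A$.
\end{dfn}

\begin{lem}\label{lem:h1}
If $\theta$ is positive and $(C,L)\in\mathfrak J$, then $H^1(C,L^\ell)=0$ for all $\ell\geq1$.
\end{lem}
\begin{proof}
Otherwise $\omega_C\otimes L^{-\ell}$ has a non-zero section. Let $A$ be a connected component of the union of the components on which it is not identically zero. The section vanishes where $A$ meets the rest of $C$, so it is a section of $\omega_A\otimes L^{-\ell}$ with finitely many zeros. Thus $\ell\deg_AL\leq2p_a(A)-2$, contradicting positivity.
\end{proof}

Let $[x_1]$ be the indicator function of the component containing $x_1$.

\begin{lem}\label{lem:positive}
Positive polarisations exist. If $n\geq1$, they can be chosen generic, and adding $[x_1]$ preserves both properties.
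\end{lem}
\begin{proof}
Let $n_0=\max(0,3-2g)$. Let $\kappa$ be the multidegree of the pullback of the log canonical bundle from the stabilisation of $(C,x_1,\ldots,x_{n_0})$. Its total degree is $\max(1,2g-2)\leq d$, so its multiple $\theta_0$ of degree $d$ satisfies $\theta_0\geq\kappa$. Let $\theta_1$ be the multidegree of $\omega_C^{\log}$ on the stable $n$-pointed curve, scaled to have degree one. Put $\theta=(1-\epsilon)\theta_0+\epsilon d\,\theta_1$ for a small rational $\epsilon>0$. If $n\geq1$, add $\epsilon'([x_1]-\theta_1)$ with $0<\epsilon'\ll\epsilon$ irrational; this makes $\theta$ generic. In either case $\theta>0$ on every component of a stable curve, and $|\theta(A)-\theta_0(A)|<\frac12$ for all $A$.

Let $(C,L)\in\mathfrak J$. Call \emph{twig} a connected subcurve of genus zero with $k=1$ and $\kappa=0$. By \eqref{eq:twosided}, $L$ has degree zero on each twig, hence on each component of a twig. Let $C'$ be $C$ with all twigs removed. We have $\kappa\geq\deg\omega_{C'}$ on each component of $C'$. Let $A\subsetneq C'$ be connected, let $A^+$ be its union with the adjacent twigs, and put $k=k_{A^+}\geq1$. Then
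\[\deg_AL\geq\theta(A^+)-\tfrac k2>2p_a(A)-2+\tfrac{k-1}2.\]
So $\deg_AL\geq2p_a(A)-1$, and this holds for $A=C'$ as well. The same inequality gives non-negative degree on every component of $C'$, except for smooth rational ones with $k\leq2$. Such a component is either exceptional, or it has $\theta(A^+)>0$ and hence degree greater than $-1$. This proves positivity.

For the last claim, $L\mapsto L(x_1)$ matches the semistable bundles for $\theta$ and for $\theta+[x_1]$.
\end{proof}

From now on $\theta$ is positive. For $n=0$ the proof produces the canonical polarisation of \cite{Cap}.

\subsection{Virtual classes and a residual formula}\label{ss:vir}
Spaces of maps, zero loci, and fibre products carry their derived structures \cite{STV}. The Artin stacks whose Chow groups we use are of finite type with affine stabilisers. A quasi-smooth morphism $\sigma$ of Deligne--Mumford type has a virtual pullback $\sigma^!$. It commutes with Chern classes and with pushforward along closed immersions, and
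\[\sigma^![Z]^\vir=[\sigma^{-1}Z]^\vir\]
for every quasi-smooth stack $Z$ mapping to the target of $\sigma$ \cite{Man,Khan}.

Let $\mathcal F$ be a perfect complex of amplitude $[0,1]$ on a stack $S$. We write $\VV(\mathcal F)$ for its derived total space, whose points are the sections of $\mathcal F$. It is quasi-smooth over $S$.

\begin{lem}\label{lem:residual}
Let $S$ be smooth and irreducible, and let $i\colon D\hookrightarrow S$ be a smooth divisor with local equation $\tau$. Let $0=\cQ_0\subseteq\cdots\subseteq\cQ_N=\cQ$ be coherent sheaves on $S$ whose successive quotients are vector bundles $Q_j$ on $D$. Put $Q_{N+1}=0$. Assume that each map $\tau\colon Q_{j+1}(-D)\to Q_j$, $1\leq j\leq N$, is injective with locally free cokernel $V_j$.

Then $\KK=\VV(\cQ[-1])$ is supported on the union of the zero section $S$ and the total space $U$ of $Q_1(-D)$, and
\[[\KK]^\vir=[S]+\frac{\Psi(0)-\Psi(z)}{z}\bigg|_{z=c_1(\OO(D))}\cap[U],\qquad\Psi(z)=\prod_{j=1}^Ne_{-jz}(V_j).\]
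\end{lem}
\begin{proof}
Each $\cQ_j$ has locally a free resolution of length one, so $\KK_j=\VV(\cQ_j[-1])$ is quasi-smooth of virtual dimension $\dim S$. For $j\geq1$ the kernel of $\tau$ on $\cQ_j$ is $\cQ_1$. Therefore the derived restriction $i^*\cQ_j[-1]$ has $H^0=Q_1(-D)$ and $H^1=\cQ_j/\tau\cQ_j$. This gives the statement on supports.

\emph{The case $N=1$.} Write $Q=Q_1$, of rank $q$. Locally $\KK$ is the zero locus of $\tau v$ in $S\times\mathbb A^q_v$. Away from the zero section its truncation is the smooth stack $U\setminus0$, and the obstruction bundle is the cokernel of the tautological injection $v\colon\OO_D(D)\to Q$. By excision,
\[[\KK]^\vir-c_{q-1}\big(Q-\OO_D(D)\big)\cap[U]\]
comes from $A_{\dim S}(S)=\mathbb Q[S]$. Restricting to $S\setminus D$ shows that it equals $[S]$. Finally, $c_{q-1}(Q-\OO_D(D))$ is the value of $(e(Q)-e_{-z}(Q))/z$ at $z=c_1(\OO(D))$.

\emph{The general case.} The morphism $\KK_j\to\VV(i_*Q_j[-1])$ is quasi-smooth, and the preimage of the zero section is $\KK_{j-1}$. The preimage of the total space of $Q_j(-D)$ is $\VV(\mathcal G_j)$, where $\mathcal G_j$ is the fibre of $i^*\cQ_j[-1]\to Q_j[-1]$ on $D$. Now $H^0(\mathcal G_j)=Q_1(-D)$, while $H^1(\mathcal G_j)=\cQ_{j-1}/\tau\cQ_j$ is filtered by $V_1,\ldots,V_{j-1}$. So $\VV(\mathcal G_j)$ is $U$ with this obstruction bundle. Pulling back the first case gives
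\[[\KK_j]^\vir=[\KK_{j-1}]^\vir+\frac{e(Q_j)-e_{-z}(Q_j)}{z}\prod_{h<j}e(V_h)\cap[U].\]
In $K$-theory, $Q_j=\sum_{h\geq j}V_h((j-h)D)$. Hence the coefficient of $[U]$ is $(p_j-p_{j-1})/z$, where
\[p_j=\prod_{h\leq j}e(V_h)\prod_{h>j}e_{(j-h)z}(V_h).\]
The sum over $j$ telescopes, with $p_N=\Psi(0)$ and $p_0=\Psi(z)$.
\end{proof}

\section{Semistable twists over aligned curves}\label{s:twist}

Let $Y,L,\beta$ be as in Theorem \ref{B}, and put $d=L\cdot\beta$. Let $\fM$ be the stack of prestable curves of type $(g,n)$ whose components are labelled by effective classes $\beta_v$ with sum $\beta$, every component of class zero being stable \cite{Cos}. It is of finite type, and \'etale over the stack of prestable curves. We write $w(v)=L\cdot\beta_v\geq0$.

\subsection{Balancing functions}
Let $G$ be a labelled graph occurring in $\fM$, with positive real edge lengths. Let $\lambda$ be a continuous piecewise-linear function on it with integral slopes, constant on the legs. We denote by $\widehat G$ the subdivision of $G$ at the \emph{break points}, the interior points of edges where $\lambda$ is not linear.

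\begin{dfn}
The function $\lambda$ is \emph{balancing} if $\lambda\geq0$, the multidegree $\ud=w+\dv\lambda$ on $\widehat G$ is semistable, and every tight set contains a zero of $\lambda$.
\end{dfn}

By Remark \ref{rem:subdiv}, this can be tested on any further subdivision. Indeed, a non-negative linear function with a zero inside an edge vanishes at its ends.

\begin{lem}\label{lem:exist}
There is at most one balancing function. It exists if the lengths are rational.
\end{lem}
\begin{proof}
Let $\lambda$ and $\lambda'$ be balancing. By Lemma \ref{lem:max}, on a common subdivision, the maximum of $\lambda'-\lambda$ is attained at a zero of $\lambda'$. So $\lambda'\leq\lambda$, and equality follows by symmetry.

For existence, rescale and subdivide so that all edges have length one. In the spirit of \cite{OS}, consider the following energy of an integer-valued function on the vertices:
\[I(\lambda)=\tfrac12\sum_{e=vv'}\big(\lambda(v)-\lambda(v')\big)^2-\sum_v\big(w(v)-\theta(v)\big)\lambda(v).\]
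It is unchanged by adding constants, and its quadratic part is positive definite modulo constants. So it has non-negative minimisers; take one for which $\sum_v\lambda(v)$ is least. If $\chi_A$ is the indicator function of $A$, expanding the squares gives
\[I(\lambda-\chi_A)-I(\lambda)=\slk(A),\]
the slack being that of $w+\dv\lambda$. Thus this multidegree is semistable. If $A$ were tight and $\lambda\geq1$ on $A$, then $\lambda-\chi_A$ would be a smaller non-negative minimiser.
\end{proof}

\begin{lem}\label{lem:shape}
Let $\lambda$ be balancing. Then $\ud\geq0$, and each edge of $G$ has at most one break point, at which $\ud=1$. Successively contracting the unstable components of degree zero produces a quasistable curve $C^\flat$, on which $\ud$ is the multidegree of a semistable line bundle. Every tight subcurve of $C^\flat$ has a component on which $\lambda=0$.
\end{lem}
\begin{proof}
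Call \emph{tail} a connected set of vertices which is contracted by stabilisation and has $k=1$. By \eqref{eq:twosided}, $\ud$ vanishes on every tail, hence at each of its vertices. The slope of $\lambda$ into a tail is therefore the total weight $w$ of that tail. In particular, $\lambda$ is non-decreasing as we move into a tail.

Every other contracted vertex $v$ lies on a chain replacing a node of the stable model. Together with its tails it forms a set with $k=2$ and $\theta=0$, so $|\ud(v)|\leq1$. Suppose that $\ud(v)=-1$. Then this set is tight and contains a zero of $\lambda$, so $\lambda(v)=0$. But then all outgoing slopes at $v$ are non-negative, and $\ud(v)\geq w(v)\geq0$, a contradiction. Applying \eqref{eq:twosided} to the whole chain with its tails, we find that at most one of its vertices has $\ud=1$. Hence $C^\flat$ is quasistable, with degree one on its exceptional components.

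Given a set of vertices of $C^\flat$, add the contracted chains between its elements and all adjacent tails. This does not change the slack, so $\ud$ is semistable on $C^\flat$. Positivity of $\theta$ gives $\ud\geq0$. If the set is tight, the enlarged set contains a zero of $\lambda$. Since $\lambda$ is non-decreasing into tails and concave along contracted chains, so does the original set.
\end{proof}

\subsection{The alignment}
The \emph{type} of a balancing function consists of $\widehat G$, the slopes, and the total preorder that $\lambda$ induces on the vertices. Let $0=\rho_0<\cdots<\rho_s$ be the values of $\lambda$ on the vertices, which we call \emph{levels}. The differences $\delta_i=\rho_i-\rho_{i-1}$ are the \emph{gaps}. Let $m_i$ be the least common multiple of the absolute slopes of the edges crossing the $i$-th gap.

\begin{prop}\label{prop:cones}
Balancing functions exist for all real edge lengths. Their types define a simplicial subdivision of the tropicalisation of $\fM$. Coordinates on each cone are given by the $\delta_i/m_i$ and by the lengths of the edges of $\widehat G$ of slope zero.
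\end{prop}
\begin{proof}
Being balancing depends only on the type. For a fixed type, the gaps and the lengths of edges of slope zero can be chosen freely, and they determine the other lengths linearly. By uniqueness, this maps an open orthant injectively to $\mathbb R_{>0}^{E(G)}$, and different types have disjoint images.

There are finitely many types. Indeed, Lemma \ref{lem:shape} bounds the number of break points, and the slopes crossing a gap add up to $(w-\ud)(A)\leq d$, where $A$ is the set of vertices above the gap. By Lemma \ref{lem:exist}, these finitely many rational cones contain all rational points of $\mathbb R_{>0}^{E(G)}$, so they cover it.

Setting a coordinate to zero contracts some edges of $\widehat G$. A set of vertices of the contracted graph has the same slack as its preimage, so the limit function is balancing. A break point either remains one or merges with a vertex of $G$. Thus each face of a cone is the cone of a type, with the remaining coordinates. Uniqueness also gives invariance under automorphisms of $G$.
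\end{proof}

We give each cone the lattice defined by these coordinates, and we subdivide the tropical curve at every point where $\lambda$ crosses a level. By \S\ref{ss:log} we obtain a smooth stack $\fB$, proper and birational over $\fM$, together with a destabilisation $\TC$ of the universal curve on which $\lambda$ is defined. We set
\[\tM_{g,n}(Y,\beta)=\oM_{g,n}(Y,\beta)\times_\fM\fB,\]
and likewise for $X$. These are proper Deligne--Mumford stacks. Their virtual classes push forward to the usual ones, by Costello's formula \cite{Cos,HW}.

\begin{cor}\label{cor:van}
Let $L$ be a line bundle of multidegree $w$ on a geometric fibre of $\TC$. Then $H^1(A,L(\lambda)^\ell)=0$ for every subcurve $A$ and every $\ell\geq1$. In particular, $\mathcal E$ is a vector bundle.
\end{cor}
\begin{proof}
By Lemma \ref{lem:shape}, $L(\lambda)$ is pulled back from a semistable line bundle on $C^\flat$ along a contraction of rational trees. Lemma \ref{lem:h1} gives the vanishing on the whole curve, and $H^1$ is right exact.
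\end{proof}

\subsection{Two-level graphs}\label{ss:two}
A ray on which $\lambda\neq0$ has one gap and no edge of slope zero. It has no break point either, since one would have $|\dv\lambda|\geq2$ there. These rays are therefore indexed by the following objects.

\begin{dfn}
A \emph{two-level graph} $\Gamma$ is a labelled graph occurring in $\fM$, with a partition of its vertices into non-empty sets $\bot$ and $\top$, and an integer $k_e\geq1$ for each edge, such that:
\begin{itemize}
\item every edge joins $\bot$ to $\top$;
\item the multidegree $\ud(v)=w(v)\pm\sum_{e\ni v}k_e$, with sign $+$ on $\bot$ and $-$ on $\top$, is semistable;
\item no tight set is contained in $\top$.
\end{itemize}
We put $m_\Gamma=\operatorname{lcm}_e(k_e)$ and $m_e=m_\Gamma/k_e$, and we denote the corresponding divisor by $D_\Gamma\subseteq\fB$.
\end{dfn}

Since $\ud\geq0$, the lower level has weight $w(\bot)\leq d-\sum_ek_e<d$.

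\begin{lem}\label{lem:order}
Each $D_\Gamma$ is smooth. The two-level graphs can be ordered so that, in every cone, higher gaps come first.
\end{lem}
\begin{proof}
Fix an ample $\OO_Y(1)$. The function $\deg\omega^{\log}|_{C_v}+3\,\OO_Y(1)\cdot\beta_v+\ud(v)$ is positive on every vertex of $\widehat G$, and additive under contractions. Order the graphs by its sum over $\top$. In a given cone this sum strictly increases as the gap descends. In particular, distinct gaps of one cone give non-isomorphic graphs, so $D_\Gamma$ has no self-intersection.
\end{proof}

Define a function $\lambda_\Gamma$ on $\TC$ as follows. On a cone whose $i$-th gap gives the ray $\Gamma$, set
\[\lambda_\Gamma=\min\big(\max(\lambda-\rho_{i-1},0),\,\delta_i\big),\qquad\rho_\Gamma=\rho_{i-1}.\]
On all other cones set $\lambda_\Gamma=0$. Then $\lambda=\sum_\Gamma\lambda_\Gamma$. In the order of Lemma \ref{lem:order}, every partial sum restricts on each cone to $\max(\lambda-\rho,0)$ for some level $\rho$.

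Over $D_\Gamma$ the curve $\TC$ is the union of two families $C^\bot$ and $C^\top$. They are glued along points $p_e\in C^\bot$ and $q_e\in C^\top$, one pair for each edge of $\Gamma$. Let $\tau$ be a local equation of $D_\Gamma$. At such a node the curve has the equation $xy=\tau^{m_e}$, where $x$ is a coordinate on the lower branch. Up to units,
\begin{equation}\label{eq:local}
1_{\lambda_\Gamma}=\begin{cases}1&\text{away from }C^\top,\\x^{k_e}&\text{at the node }e,\\\tau^{m_\Gamma}&\text{along the rest of }C^\top.\end{cases}
\end{equation}
The tangent lines at the node satisfy $T_{p_e}\otimes T_{q_e}=\OO(m_eD_\Gamma)|_{D_\Gamma}$.

\section{Quantum Lefschetz in every genus}\label{s:QL}

\subsection{The boundary terms}
We abbreviate $\tM=\tM_{g,n}(Y,\beta)$ and write $L$ for $f^*L$. For a function $\mu$ on $\TC$ we put $E(\mu)=\bigoplus_aL(\mu)^{\ell_a}$. Let $W$ be the section of $E$ defining $X$.

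\begin{dfn}
Let $\cM_\Gamma\subseteq\tM\times_\fB D_\Gamma$ be the zero locus of $f^*W\in R\pi^\bot_*E$, where $\pi^\bot$ is the projection from $C^\bot$. It parametrises maps sending $C^\bot$ to $X$.
\end{dfn}

Cutting the curve along the edges of $\Gamma$ and stabilising gives a morphism of smooth stacks $D_\Gamma\to[\prod_v\fM_v/\operatorname{Aut}\Gamma]$. Here $\fM_v$ is the stack of labelled curves with the discrete data of $v$. The class $[\cM_\Gamma]^\vir$ is the Gysin pullback, along this morphism, of the class induced by
\begin{equation}\label{eq:split}
\Delta_Y^!\Big(\prod_{v\in\bot}[\oM_v(X)]^\vir\times\prod_{v\in\top}[\oM_v(Y)]^\vir\Big),
\end{equation}
where $\Delta_Y$ imposes one diagonal of $Y$ for each edge.

\begin{dfn}
On $\tM\times_\fB D_\Gamma$, put $H_e=c_1(L|_{p_e})$ and $\psi_e=-c_1(T_{p_e})$. Let
\[R_a=\pi^\top_*\big(L(\lambda-\rho_\Gamma)^{\ell_a}|_{C^\top}\big),\]
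which is a vector bundle by Corollary \ref{cor:van}. Define
\begin{equation}\label{eq:gamma}
\begin{aligned}
\Phi_\Gamma(t)&=\prod_a\bigg(e_{-\ell_at}(R_a)\prod_{e}\prod_{i=1}^{\ell_ak_e-1}\Big(\ell_aH_e-i\psi_e-\frac{it}{k_e}\Big)\bigg),\\
\gamma_\Gamma&=m_\Gamma\,\frac{\Phi_\Gamma(0)-\Phi_\Gamma(t)}{t}\bigg|_{t=m_\Gamma c_1(\OO(D_\Gamma))}.
\end{aligned}
\end{equation}
The division takes place in the polynomial ring in $t$. Monodromy may permute the edges, so the products over $e$ are read as Chern classes of the corresponding direct sums.
\end{dfn}

For $\mu\geq0$, multiplying $f^*W$ by the powers of $1_\mu$ gives a section $\sigma_\mu$ of $R\pi_*E(\mu)$. Let $\cM(\mu)\subseteq\tM$ be its derived zero locus. Mapping stacks commute with fibre products, so $\cM(0)=\tM_{g,n}(X,\beta)$. At the other extreme, $\sigma_\lambda$ is a section of the vector bundle $\mathcal E$, and $[\cM(\lambda)]^\vir$ is its localised Euler class on $[\tM]^\vir$. Theorem \ref{B} therefore follows from the next statement.

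\begin{thm}\label{thm:QL}
In $A_*(\cM(\lambda))$ we have
\[[\cM(\lambda)]^\vir=[\cM(0)]^\vir+\sum_\Gamma\gamma_\Gamma\cap[\cM_\Gamma]^\vir.\]
\end{thm}

For the proof, fix $\Gamma$. Let $\mu$ be the sum of the $\lambda_{\Gamma'}$ over the graphs preceding $\Gamma$, and let $\mu'=\mu+\lambda_\Gamma$. Let $S$ be the stack of line bundles $L$ of multidegree $w$ on the fibres of $\TC\to\fB$. It is smooth over $\fB$ with connected fibres, hence smooth and irreducible. Let $D\subseteq S$ be the preimage of $D_\Gamma$. Over $D$ we have $\mu=0$ near $C^\bot$, and $\mu'=\lambda-\rho_\Gamma$ near $C^\top$.

\subsection{First step: the filtration}
On the universal curve over $S$, the map $E(\mu)\to E(\mu')$ is injective. Let $\cT$ be its cokernel and put $\cQ=R\pi_*\cT$, so that there is an exact triangle
\begin{equation}\label{eq:tri}
\cQ[-1]\to R\pi_*E(\mu)\to R\pi_*E(\mu').
\end{equation}

\begin{lem}\label{lem:filt}
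The complex $\cQ$ is a sheaf satisfying the hypotheses of Lemma \ref{lem:residual}, with $\Psi(z)=\Phi_\Gamma(m_\Gamma z)$. Over $D$, the map induced by \eqref{eq:tri} fits in an exact triangle
\[Q_1(-D)\to R\pi_*E(\mu)|_D\to R\pi^\bot_*E.\]
\end{lem}
\begin{proof}
The statement is compatible with direct sums, so assume $E=L^\ell$. Write $m=m_\Gamma$. Let $\cT_j\subseteq\cT$ be the subsheaf killed by $\tau^j$. By \eqref{eq:local}, $\cT$ is supported on $C^\top$, and away from the $q_e$ it is locally $\tau^{-\ell m}\OO/\OO$. At $q_e$ it is \'etale locally $x^{-\ell k_e}B/B$, where $B=\OO_S[x,y]/(xy-\tau^{m_e})$. Since $x^{-1}=\tau^{-m_e}y$, we have
\[x^{-\ell k_e}B/B=\bigoplus_{i\geq1}\big(\tau^{-m_e\min(i,\ell k_e)}\OO_S/\OO_S\big)\,y^i.\]
So $\cT_{\ell m}=\cT$. For $1\leq j\leq\ell m$, the quotient $\cT_j/\cT_{j-1}$ has local basis $\tau^{-j}y^i$, $i\geq\lceil j/m_e\rceil$, over $\OO_D$. Multiplying by $\tau^j$ and restricting to $C^\top$ therefore gives
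\begin{equation}\label{eq:graded}
\cT_j/\cT_{j-1}=L(\mu)^\ell|_{C^\top}\Big(-\sum_e\lceil j/m_e\rceil q_e\Big)\otimes\OO(jD).
\end{equation}
Under this identification, multiplication by $\tau$ becomes the natural inclusion.

For $j=\ell m$, the sheaf \eqref{eq:graded} is $L(\mu')^\ell|_{C^\top}=L(\lambda-\rho_\Gamma)^\ell|_{C^\top}$, which has no $H^1$ on the fibres by Corollary \ref{cor:van}. On each fibre the other quotients contain this one with finite colength, so they have no $H^1$ either. Hence $\cQ$ is a sheaf, filtered by $\cQ_j=\pi_*\cT_j$, and the quotients $Q_j$ are vector bundles on $D$.

The maps $Q_{j+1}(-D)\to Q_j$ are injective, and their cokernels can be read off from \eqref{eq:graded}. The last one is $V_{\ell m}=\pi^\top_*L(\lambda-\rho_\Gamma)^\ell$. For $j<\ell m$, the bundle $V_j$ has one summand for each edge such that $j=im_e$ with $i$ an integer, namely
\[L^\ell|_{q_e}\otimes T_{q_e}^{-i}\otimes\OO(im_eD)=L^\ell|_{p_e}\otimes T_{p_e}^{\,i}.\]
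Its factor in $\Psi(z)$ is $\ell H_e-i\psi_e-im_ez$. This proves that $\Psi(z)=\Phi_\Gamma(mz)$.

Finally, over $D$ the kernel of $E(\mu)\to E(\mu')$ is $\cT_1(-D)=E(\mu)|_{C^\top}(-\sum_eq_e)$. This is the subsheaf of sections vanishing on $C^\bot$. The quotient by it is $E|_{C^\bot}$, and applying $R\pi_*$ gives the last triangle.
\end{proof}

\subsection{Second step: quasi-smoothness}
The section $\sigma_\mu$ defines a representable morphism over $S$,
\[\sigma\colon\tM\to\VV(R\pi_*E(\mu)).\]

\begin{lem}\label{lem:qs}
The morphism $\sigma$ is quasi-smooth in a neighbourhood of $\cM(\mu')$.
\end{lem}
\begin{proof}
Let $\operatorname{At}(L)$ be the Atiyah bundle, that is, the relative tangent bundle of the morphism $Y\to B\mathbb G_m$ given by $L$. The differential $dW\colon\operatorname{At}(L)\to E$ is surjective along $X$, by transversality. At a point $(C,f)$, the relative tangent complex of $\sigma$ is the fibre of the map on $R\Gamma$ induced by
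\[f^*\operatorname{At}(L)\xrightarrow{\ dW\ }E\longrightarrow E(\mu).\]
We need this map to be surjective on $H^1$. For that it suffices that its cokernel $\mathcal K$ has no $H^1$.

Let $(C,f)\in\cM(\mu')$, and let $A\subseteq C$ be the union of the components on which $\mu'>0$. Every other component maps to $X$, and $1_\mu$ is generically non-zero on it. Thus $\mathcal K\to\mathcal K|_A$ has a kernel of finite support, and $H^1(\mathcal K)$ is a quotient of $H^1(A,E(\mu))$.

On this fibre $\mu'=\max(\lambda-\rho,0)$ for some level $\rho$. Hence $E(\mu')|_A\cong E(\lambda)|_A$, which has no $H^1$ by Corollary \ref{cor:van}. Away from $D$ we have $\mu=\mu'$, and we are done. Over $D$ we have $A=C^\top$ and $L(\mu)|_A\cong L(\mu')|_A(\sum_ek_eq_e)$, so the vanishing persists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QL}]
By Lemmas \ref{lem:residual} and \ref{lem:filt}, the stack $\KK=\VV(\cQ[-1])$ satisfies
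\[[\KK]^\vir=[S]+\gamma_\Gamma\cap[U].\]
All three stacks map to $\VV(R\pi_*E(\mu))$. The derived preimage of $S$ under $\sigma$ is $\cM(\mu)$. By \eqref{eq:tri}, that of $\KK$ is $\cM(\mu')$. By the last part of Lemma \ref{lem:filt}, that of $U$ is $\cM_\Gamma$. Lemma \ref{lem:qs} shows that these preimages are quasi-smooth, and allows us to apply $\sigma^!$. We obtain
\[[\cM(\mu')]^\vir=[\cM(\mu)]^\vir+\gamma_\Gamma\cap[\cM_\Gamma]^\vir.\]
Push this identity forward to $\cM(\lambda)$ and sum over $\Gamma$.
\end{proof}

\begin{cor}
Formula \eqref{eq:main} determines the images of all the classes $[\oM_{g,n}(X,\beta)]^\vir$, $2g-2+n>0$, in $A_*(\oM_{g,n}(Y,\beta))$ from the virtual classes of $Y$ and from the images with $g\geq1$ and $L\cdot\beta\leq2g-2$.
\end{cor}
\begin{proof}
In genus zero the images are Euler classes \cite{KKP}. In positive genus we use induction on $L\cdot\beta$. The class $\gamma_\Gamma$ is defined on the ambient space, and Gysin pullbacks commute with pushforward. By \eqref{eq:split}, the contribution of $\Gamma$ thus depends only on the images attached to its lower vertices, which have smaller degree.
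\end{proof}

\section{A smooth modular compactification of $\cM_{g,n}(\PP^r,d)$}\label{s:P}

\subsection{The moduli space}
Let $Y=\PP^r$ and $L=\OO(1)$.

\begin{dfn}
The stack $\cP=\cP_{g,n}(\PP^r,d)$ parametrises pairs $(C,L)\in\mathfrak J$ together with $s\in H^0(C,L)^{\oplus r+1}$ which does not vanish identically on any tight subcurve.
\end{dfn}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Smoothness.} By Lemma \ref{lem:h1}, each $R\pi_*L^\ell$ is a vector bundle on $\mathfrak J$. The condition on $s$ is constructible. Its failure is stable under specialisation, because the limit of a tight subcurve is tight. So $\cP$ is open in the total space of $\pi_*L^{\oplus r+1}$. It is therefore smooth, irreducible, and of finite type, of dimension
\[4g-4+n+(r+1)(d+1-g).\]
This is the virtual dimension of the space of stable maps. The open substack where $C$ is smooth and $s$ has no zero is $\cM_{g,n}(\PP^r,d)$. It is non-empty, since a general line bundle of degree $d>g$ is globally generated.

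\emph{The morphism.} Let $s$ be the tuple of sections defining the universal map on $\tM$. Stabilising $\TC$ with respect to the weights $\ud\geq0$ gives a family of curves $C^\flat$. The bundle $L(\lambda)$ and the sections $s\cdot1_\lambda$ descend to it. As $s$ has no zeros, Lemma \ref{lem:shape} shows that
\[\varphi=\big(C^\flat,\,L(\lambda),\,s\cdot1_\lambda\big)\]
takes values in $\cP$.

Suppose that $C^\flat$ is smooth. The source of the stable map then consists of $C^\flat$ and some tails, each of positive degree by stability. The sections $s\cdot1_\lambda$ vanish at the points where these tails are attached. Hence $\varphi$ is an isomorphism over $\cM_{g,n}(\PP^r,d)$.

\emph{Properness.} It suffices to check the valuative criterion for traits whose generic point lies in the dense open substack $\cM_{g,n}(\PP^r,d)$. Limits exist because $\tM$ is proper and maps to $\cP$.

Let $(C_i,L_i,s_i)$, $i=1,2$, be two families with an identification of their generic fibres. The minimal resolution $\Sigma$ of the common stable model dominates both curves, and its dual graph subdivides theirs. On $\Sigma$ the identification extends to $L_2=L_1(\sum_v\nu(v)\Sigma_v)$ for unique integers $\nu(v)$, and
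\[\operatorname{ord}_{\Sigma_v}s_2=\operatorname{ord}_{\Sigma_v}s_1+\nu(v)\geq\nu(v).\]
By Lemma \ref{lem:max} and Remark \ref{rem:subdiv}, the maximum of $\nu$ is attained on a tight subcurve of $C_2$. It is therefore attained at a component where $\operatorname{ord}s_2=0$, so $\nu\leq0$. By symmetry $\nu=0$. Both $C_i$ are now obtained from $\Sigma$ by contracting the unstable components of degree zero, so the identification extends.

Thus $\cP$ is proper. Its stabilisers are proper and affine, hence finite, and so it is a Deligne--Mumford stack.

\emph{Virtual classes.} For dimension reasons $\varphi_*[\tM]^\vir$ is a multiple of $[\cP]$. The multiple is one, because $\varphi$ is an isomorphism over the unobstructed locus $\cM_{g,n}(\PP^r,d)$.
\end{proof}

\subsection{Reduced invariants}
Let $X\subseteq\PP^r$ be a smooth complete intersection, with equations $W_a$ of degrees $\ell_a$.

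\begin{dfn}
Let $\cP_{g,n}(X,d)\subseteq\cP$ be the zero locus of the section $(W_a(s))_a$ of $\bigoplus_a\pi_*L^{\ell_a}$. The \emph{reduced class} $[\cP_{g,n}(X,d)]^\red$ is the localised Euler class of this section.
\end{dfn}

To sum over degrees, assume $n\geq1$. Fix a generic positive $\theta$ of degree $d$, and use $\theta+j[x_1]$ in degree $d+j$; see Lemma \ref{lem:positive}. Let $\cL$ be the universal line bundle over $\oJ$, and let $\psi_1$ be the cotangent class at $x_1$. Put
\[\Theta(\zeta)=\frac{\prod_ae_{\ell_a\zeta}(\pi_*\cL^{\ell_a})}{e_\zeta(\pi_*\cL)^{r+1}},\qquad I_X(q,\zeta,z)=\sum_{j\geq0}q^j\,\frac{\prod_a\prod_{i=1}^{\ell_aj}(\ell_a\zeta+iz)}{\prod_{i=1}^j(\zeta+iz)^{r+1}}.\]
The second series is the $I$-function of $X$ without its exponential prefactor.

We will see that $p\colon\cP_{g,n}(\PP^r,d+j)\to\oJ$ is a projective bundle; let $\xi$ be its hyperplane class. The closed formula of Theorem \ref{C} states that, for every $b\geq0$,
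\begin{equation}\label{eq:I}
\sum_{j\geq0}q^j\,p_*\big(\xi^b\cap[\cP_{g,n}(X,d+j)]^\red\big)=[\zeta^{-1}]\Big(\zeta^b\,I_X(q,\zeta,-\psi_1)\,\Theta(\zeta)\Big)\cap[\oJ].
\end{equation}
Here $[\zeta^{-1}]$ extracts the coefficient of $\zeta^{-1}$ in the expansion at $\zeta=\infty$.

\begin{proof}[Proof of Theorem \ref{C}]
The bundle and the section defining the reduced class pull back along $\varphi$ to $\mathcal E$ and $\sigma_\lambda$. Localised Euler classes commute with proper pushforward. Theorems \ref{A} and \ref{thm:QL} therefore give
\[[\cP_{g,n}(X,d)]^\red=\varphi_*[\tM_{g,n}(X,d)]^\vir+\sum_\Gamma\varphi_*\big(\gamma_\Gamma\cap[\cM_\Gamma]^\vir\big).\]

For a generic polarisation, a tight subcurve contains every non-exceptional component. A section vanishing on all these components is zero, since $L$ has degree one on the others. So the condition on $s$ reduces to $s\neq0$, and
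\[\cP_{g,n}(\PP^r,d+j)=\PP\big(\pi_*\cL(jx_1)^{\oplus r+1}\big),\]
with universal line bundle $\cL(jx_1)\otimes\OO(1)$. Recall that $\cL$ is trivial along $x_1$. Filtering by the order of pole there, and using Lemma \ref{lem:h1}, we find
\[e_{\ell\zeta}\big(\pi_*\cL^\ell(\ell jx_1)\big)=e_{\ell\zeta}(\pi_*\cL^\ell)\prod_{i=1}^{\ell j}(\ell\zeta-i\psi_1).\]
On a projective bundle $\PP(V)$ one has $p_*F(\xi)=[\zeta^{-1}]\big(F(\zeta)/e_\zeta(V)\big)$ for every polynomial $F$. This gives \eqref{eq:I}.

Suppose that $\sum_a\ell_a=r+1$, and put $\Lambda=\prod_a\ell_a^{\ell_a}$. The coefficient of $q^j$ in $I_X(q,\zeta,-\psi_1)$ is
\[\Lambda^j\exp\Big(-\sum_{h\geq1}\frac{S_h(j)}h\Big(\frac{\psi_1}\zeta\Big)^h\Big),\qquad S_h(j)=\sum_a\sum_{i=1}^{\ell_aj}\Big(\frac i{\ell_a}\Big)^h-(r+1)\sum_{i=1}^ji^h.\]
The terms in $j^{h+1}$ cancel, so $S_h$ is a polynomial of degree at most $h$. The class $\psi_1$ is pulled back from $\oM_{g,n}$, so $\psi_1^{3g-2+n}=0$. The coefficient of $q^j$ is thus $\Lambda^j$ times a polynomial in $j$ of degree at most $3g-3+n$. Hence \eqref{eq:I} is a polynomial in $(1-\Lambda q)^{-1}$ of degree at most $3g-2+n$.
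\end{proof}

\begin{exa}
We check Theorem \ref{B} for the quintic threefold with $g=n=d=1$, inserting the hyperplane class $H$ at $x_1$. Let $\eta$ be the first Chern class of the Hodge bundle, so that $\eta^2=0$.

\emph{The Euler class.} There are no maps from smooth curves in this degree, but $\cP$ and $\varphi$ are still defined. We have $\cP=\PP^4\times\oM_{1,2}$, with universal bundle $\OO(x_2)\otimes\OO_{\PP^4}(1)$. The general fibre of $\varphi$ is the $\PP^3$ of lines through a point. Its obstruction bundle is the tautological quotient, so again $\varphi_*[\tM]^\vir=[\cP]$.

Let $\Delta=\{x_1=x_2\}$. The classes $\varphi^*(H+\Delta)$ and $\operatorname{ev}_1^*H$ differ by the divisor where $x_1$ lies on the line, whose virtual class is killed by $\varphi_*$. Since $c(\pi_*\OO(5x_2))=1-14\eta$, the left-hand side of \eqref{eq:main} gives
\[\int_\cP(H+\Delta)(-14\eta)(5H)^4=-\tfrac{8750}{24}.\]

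\emph{The boundary terms.} There are two graphs. Both have a contracted vertex of genus one below, a line above, and one edge of slope one. Let $\psi$ and $\psi'$ be the lower and upper cotangent classes at the node. Then $t=-\psi-\psi'$, and
\[\gamma_\Gamma=\frac{F(\psi')-F(-\psi)}{\psi'+\psi},\qquad F(z)=\prod_{i=1}^5(5H+iz)=120z^5+1370Hz^4+\cdots.\]
The lower vertex contributes $5H\big(c_3(X)-\eta c_2(X)\big)=-200H^4-50\eta H^3$. The invariants of lines in $\PP^4$ that we need are
\[\langle H^4\psi^3\rangle=1,\qquad\langle H^4\psi^3,H\rangle=1,\qquad\langle H^3\psi^4,H\rangle=-4.\]
The graph with $x_1$ below contributes $\frac{50\cdot120}{24}=\frac{6000}{24}$. The graph with $x_1$ above contributes $\frac{200\cdot120-50(1370-4\cdot120)}{24}=-\frac{20500}{24}$. Formula \eqref{eq:main} then gives
\[N_{1,1}=\frac{-8750-6000+20500}{24}=\frac{2875}{12},\]
which is the known genus one, degree one invariant of the quintic.
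\end{exa}

\end{document}
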